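\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{corol}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newtheorem*{question}{Question}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathsf F}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\C}{\mathsf C}
\newcommand{\Sf}{\mathrm{Sym}_{\mathrm{fin}}}

\begin{document}

\title[An embedding theorem for amenable groups of type $\FP_\infty$]{F\o lner functions and an embedding theorem for amenable groups of type $\FP_\infty$}
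\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable amenable group embeds in an amenable group of type $\FP_\infty$. In particular the F\o lner functions of amenable groups of type $\FP_\infty$ admit no universal bound, which settles the homological form of a question of Gromov, and Kropholler's theorem on elementary amenable groups of type $\FP_\infty$ does not extend to amenable groups. The embedding applies to every countable group, and it also preserves soficity and the absence of non-abelian free subgroups.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how far finiteness conditions restrict the subgroups and the F\o lner function of an amenable group.

For a group $G$ with a finite generating set $S$, the \emph{F\o lner function} $F_{G,S}(n)$ is the least size of a non-empty finite set $\Omega\subset G$ with $|\Omega\setminus s\Omega|\le|\Omega|/n$ for all $s\in S$. It is finite for all $n$ exactly when $G$ is amenable. A module is of \emph{type $\FP_n$} if it has a projective resolution that is finitely generated in degrees $\le n$. The group $G$ is of type $\FP_n$ if the trivial $\Z G$-module $\Z$ is, and of \emph{type $\FP_\infty$} if this holds for every $n$. Type $\FP_1$ means finite generation, finite presentability implies $\FP_2$, and a finitely presented group of type $\FP_\infty$ is said to be of type $\mathrm F_\infty$.

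Erschler \cite{Er} showed that finite generation puts no bound on F\o lner functions. Gromov \cite[p.~578]{Gr} asked whether finite presentability gives a universal recursive bound, and Cavaleri \cite{Ca} proved that each recursively presented amenable group has a recursive bound of its own. Among elementary amenable groups, the condition $\FP_\infty$ is far more restrictive than finite presentability. By work of Kropholler \cite{Kr,KMN}, an elementary amenable group of type $\FP_\infty$ is finitely presented, virtually solvable, virtually torsion-free and of finite Hirsch length. This suggests the following form of Gromov's problem.

\begin{question}
Which groups are subgroups of amenable groups of type $\FP_\infty$? Is there a universal bound for the F\o lner functions of amenable groups of type $\FP_\infty$?
\end{question}

Without amenability, such questions go back to Higman \cite{Hi}. Leary \cite{Le} embedded every countable group in a group of type $\FP_2$, Bartholdi and Mikhailov \cite{BM} did the same for $\FP_n$ with $n$ finite, and \cite{OA1} embeds every recursively presented group in a group of type $\mathrm F_\infty$. These theorems do not provide amenable overgroups. Our main result is the following.

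\begin{theo}\label{A}
Every countable amenable group embeds in an amenable group of type $\FP_\infty$. The same holds with ``amenable'' replaced by ``sofic'' or by ``without non-abelian free subgroups''.
\end{theo}

It follows from a more precise statement. Write $\Sf$ for the group of finitely supported permutations of $\N$, and $B\wr\Sf=(\bigoplus_\N B)\rtimes\Sf$. A group is \emph{acyclic} if its integral homology vanishes in positive degrees.

\begin{theo}\label{B}
For every countable acyclic group $B$ there is an exact sequence
$$1\longrightarrow B\wr\Sf\longrightarrow G\longrightarrow \overline G\longrightarrow 1$$
with $G$ of type $\FP_\infty$ and $\overline G$ simple and amenable.
\end{theo}
\begin{proof}
Combine Theorems \ref{minimal}, \ref{ext} and \ref{FP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Each of the three classes is closed under finite direct products, increasing unions, and extensions with amenable quotient (see \cite{ES} for soficity). By Lemma \ref{binate}, a countable group in the class embeds in a countable acyclic group $B$ in the class. The group $G$ of Theorem \ref{B} is an extension of $\bigoplus_\N B$ with amenable quotient.
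\end{proof}

\begin{corol}
\leavevmode
\begin{itemize}
\item[(i)] For every $f\colon\N\to\N$ there is an amenable group of type $\FP_\infty$ whose F\o lner function is eventually larger than $f$.
\item[(ii)] There is an amenable group of type $\FP_\infty$ containing every finitely presented amenable group. It contains all finite groups and has infinite rational cohomological dimension.
\end{itemize}
\end{corol}
\begin{proof}
Let $H\le G$ be generated by $h$ elements of length at most $\ell$. Intersecting a F\o lner set of $G$ with a suitable right coset of $H$ gives $F_H(n)\le F_G(h\ell n)$. So (i) follows by applying Theorem \ref{A} to the groups of \cite{Er}. For (ii), apply it to a direct sum.
\end{proof}

Thus Cavaleri's theorem fails if recursive presentability is replaced by $\FP_\infty$. We do not obtain finitely presented groups, so we do not answer Gromov's question in its original form.

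The group $G$ is a topological full group, as are the simple amenable groups of Juschenko and Monod \cite{JM}; a finitely presented simple amenable group was recently constructed in \cite{OA2}. Our groupoid comes from a hierarchy of coloured cell complexes with three features.
\begin{itemize}
\item The scales of consecutive levels are very far apart. This gives amenability.
\item The dimension grows with the level, and two different complexes disagree along a highly acyclic grid of walls. This gives the finiteness properties.
\item One exceptional complex contains a universal cover of $K(B,1)$, spread out over all the levels so as to have bounded geometry. This puts $B$ inside $G$, with no finiteness assumption on $B$.
\end{itemize}

Several ideas are borrowed. Amenability through separated scales appears in \cite{OOS}, and hierarchies whose levels simulate one another appear in \cite{DRS}. The isolated orbit is modelled on Houghton's groups, and Lemma \ref{syz} is a form of Brown's criterion; see \cite{Br} for both. Complexes of disjoint embeddings come from homological stability \cite{SW,Li}. The strategy of showing that the last obstruction is a trivial module is inspired by the theory of Steinberg groups, cf.\ \cite{KM}.

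\medskip
\noindent The sections have the following contents.
\begin{itemize}
\item[\S\ref{prel}] Conventions, quoted results and general lemmas.
\item[\S\ref{subst}] The substitution and its groupoid.
\item[\S\ref{min}] The minimal set of the groupoid and the group $\overline G$.
\item[\S\ref{exts}] The exact sequence of Theorem \ref{B}.
\item[\S\ref{emb}] Acyclicity of certain complexes of embeddings.
\item[\S\ref{fin}] The proof that $G$ is of type $\FP_\infty$.
\item[\S\ref{QR}] Open questions.
\end{itemize}

\section{Preliminaries}\label{prel}

A \emph{complex} is a regular CW complex. The \emph{open star} of a cell is the union of the open cells having it as a face, and it is contractible. A complex is \emph{$n$-acyclic} if $\widetilde H_q=0$ for $q\le n$. For $n=-1$ this means non-empty, and for $n<-1$ it is no condition.

\begin{lemma}\label{fibre}
Let $f\colon Q\to Q'$ be a map of complexes which, over each open cell $\tau$ of $Q'$, is the projection from a product $\tau\times F_\tau$ with its product cells. If each $F_\tau$ is $(n-\dim\tau)$-acyclic, then $f$ is an isomorphism on $H_q$ for $q\le n$.
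\end{lemma}
\begin{proof}
Filter the algebraic mapping cone by $\dim\tau$. The graded pieces have homology $\bigoplus_\tau\widetilde H_q(F_\tau)$ in degree $\dim\tau+q+1$, so the cone has no homology in degrees $\le n+1$.
\end{proof}

Our groupoids are \'etale, with compact, metrizable, totally disconnected unit space. An \emph{embedding} $e\colon T\to U$ of clopen sets is a compact open bisection with source $T$ and range contained in $U$. We write $e(y)$ for the range of its arrow at $y$. Two clopen sets are \emph{equivalent} if one embeds onto the other. The \emph{full group} $\F(V)$ consists of the embeddings of $V$ onto itself, and $\F(U)\le\F(V)$ for $U\subset V$. The normal subgroup $\A(V)$ is generated by the elements of order three that cyclically permute three disjoint clopen sets and are trivial elsewhere.

A principal groupoid is \emph{almost finite} if for every compact set $D$ of arrows and every $\varepsilon>0$ there is a compact open subgroupoid $\mathcal K$, containing all units, with $|D\mathcal Kx\setminus \mathcal Kx|<\varepsilon|\mathcal Kx|$ for all $x$. A groupoid is \emph{expansive} if the products of some finite set of compact open bisections form a basis of its topology. We use three published results.

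\begin{theorem}[{Matui \cite[Lemma 6.7, Theorem 6.12]{Ma1}, \cite[Theorem 4.7]{Ma2}}]\label{matui}
A minimal, principal, almost finite groupoid on a Cantor set has invariant probability measures, and:
\begin{itemize}
\item[(i)] (comparison) if $\mu(T)<\mu(U)$ for all such measures $\mu$, then $T$ embeds in $U$;
\item[(ii)] non-empty clopen sets with the same class in $H_0$ are equivalent;
\item[(iii)] the commutator subgroup of the full group is simple.
\end{itemize}
\end{theorem}

\begin{theorem}[{Li \cite[Theorems A and B]{Li}}]\label{li}
Let $\HH$ be a minimal groupoid on a Cantor set, with comparison. There is a connective spectrum $\mathbb K$ with homology $H_*(\HH)$ such that the full group of $\HH$ has the homology of the base component $\Omega_0^\infty\mathbb K$.
\end{theorem}

If $H_*(\HH)$ is a rational vector space concentrated in degree $0$, then $\mathbb K$ is an Eilenberg--MacLane spectrum, $\Omega_0^\infty\mathbb K$ is contractible, and the full group is acyclic.

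\begin{theorem}[{Nekrashevych \cite[Theorem 1.2]{Ne}}]\label{nek}
For an expansive groupoid on a Cantor set $V$ with infinite orbits, $\A(V)$ is finitely generated.
\end{theorem}

\begin{lemma}\label{countable}
A groupoid with countable unit space and amenable isotropy groups has an amenable full group.
\end{lemma}
\begin{proof}
For a closed invariant set $W$, let $N_W$ be the kernel of restriction to $W$. A bisection is trivial on an open set of points, so $N_{\bigcap W_i}=\bigcup N_{W_i}$ for every chain $(W_i)$. Hence there is a minimal $W$ with $N_W$ amenable. If $W\ne\emptyset$, it has an isolated point. Remove its orbit to get $W'$. By compactness, elements of $N_{W'}$ have finite support in $W$. So $N_{W'}/N_W$ embeds in the wreath product of an isotropy group with a finitary symmetric group, and $N_{W'}$ is amenable. This contradiction shows that $W=\emptyset$.
\end{proof}

\begin{lemma}\label{binate}
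Every countable group $H_0$ lies in a countable acyclic group $\bigcup_iH_i$, where $H_{i+1}=D_i\rtimes\Z$ and $D_i$ is an increasing union of finite powers of $H_i$.
\end{lemma}
\begin{proof}
Let $D_i$ consist of the functions $\Z\to H_i$ that are trivial near $-\infty$ and constant near $+\infty$, with $\Z$ acting by the shift. Put $H_i$ at the coordinate $0$. Let $\psi(h)$ be equal to $h$ on $[1,\infty)$ and trivial elsewhere. Then $\psi(H_i)$ commutes with $H_i$, and the shift conjugates $\psi(h)$ to $h\psi(h)$. So the union is binate, hence acyclic \cite{Be}.
\end{proof}

Fix $n\ge1$. For a module $M$ of type $\FP_n$, choose a projective resolution $P_*$ that is finitely generated in degrees $\le n$, and put $K(M)=\ker(P_n\to P_{n-1})$. Then $M$ is of type $\FP_{n+1}$ if and only if $K(M)$ is finitely generated. For a group $G$ of type $\FP_n$, put $K_G=K(\Z)$. If $H\le G$ are both of type $\FP_n$, a choice of $H$-chain map between the resolutions gives a map $\iota\colon K_H\to K_G$.

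\begin{lemma}\label{syz}
Let $C_{n+1}\to\dots\to C_0\to M\to0$ be an exact sequence of modules of type $\FP_n$, and let $f$ be a chain map lifting $C_0\to M$. Then $K(M)$ is the sum of $f(K(C_0))$ and a finitely generated submodule.
\end{lemma}
\begin{proof}
The kernel $M_1$ of $C_0\to M$ is of type $\FP_n$, being resolved by $C_1,\dots,C_{n+1}$. Write $f\colon P'_*\to P_*$, and let $D_i=P_i\oplus P'_{i-1}$ be its cone. The only homology of $D_*$ is $M_1$, in degree $1$. The module $Z_1$ of $1$-cycles is finitely generated projective, and $\cdots\to D_3\to D_2\to Z_1$ is a projective resolution of $M_1$. By Schanuel's lemma $\partial D_{n+1}$ is finitely generated. So it equals $\partial(P''\oplus P'_n)$ for some finitely generated $P''\subset P_{n+1}$.

For $\kappa\in K(M)$ the element $(\kappa,0)$ is a boundary. Thus $(\kappa,0)=(\partial a+f(b),-\partial b)$ with $a\in P''$, and then $b\in K(C_0)$.
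\end{proof}

\begin{lemma}\label{central}
Let $H\le G$ be of type $\FP_n$, and let $H'\le G$ be finitely generated and commute with $H$. Then $H'$ fixes $\iota(K_H)$ pointwise modulo a finitely generated submodule of $K_G$.
\end{lemma}
\begin{proof}
For a generator $h$ of $H'$, the $H$-chain maps $\iota$ and $h\iota$ are homotopic, say by $s$. On $K_H$ we have $h\iota-\iota=\partial s$, and $s$ is defined on a finitely generated module containing $K_H$. Take the $G$-submodule generated by the images of these finitely many maps $\partial s$.
\end{proof}

\section{A substitution of growing dimension}\label{subst}

From now on $B$ is a countable acyclic group. Choose finite connected simplicial complexes $\B_1\subset\B_2\subset\cdots$ whose union is a $K(B,1)$, and let $\widetilde\B_k$ be the preimage of $\B_k$ in the universal cover. Put
$$d_k=k+2,\qquad m_k=(k+1)!,$$
and let $L_k\ge100d_k$ be multiples of $3$, to be chosen in Section \ref{min}. When $k$ is fixed we write $d,m,L$.

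A \emph{label of level $k$} consists of:
\begin{itemize}
\item[(L1)] a subset of $\{1,\dots,d\}$ or a vertex of $\B_{k+1}$;
\item[(L2)] $3d$ residues modulo $3$ and $3d$ bits;
\item[(L3)] $d+d^2$ further bits.
\end{itemize}
Let $\C_k$ be the finite connected complex with one cell for each product of simplices whose vertices carry distinct labels, up to label-preserving isomorphism. Its cells are called \emph{colours}. It does not depend on any $L_j$.

We regard $\B_k$ as a subcomplex of $\C_k$. A vertex $b$ is identified with the label having $b$ in (L1), all residues zero and all bits true in (L2), and the first $d$ bits false and the others true in (L3).

\begin{definition}
A \emph{$k$-complex} is a complex $O$ with a map $c\colon O\to\C_k$ that sends each closed cell isomorphically onto a closed cell and is injective on each open star. It is \emph{plain} if no vertex is sent to $\B_k$.
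\end{definition}

Both $\C_k$ and $\widetilde\B_k$ are $k$-complexes. Two cells are \emph{linked} if their closures meet. The \emph{$r$-pattern} at a cell $v$ is the coloured subcomplex, rooted at $v$, formed by the closed cells within $r$ links of $v$.

Isomorphism classes of connected $k$-complexes rooted at a cell form a compact space, topologized by patterns. Isomorphism classes of doubly rooted connected $k$-complexes form an \'etale groupoid over it: a basic bisection moves the root to a prescribed cell of a prescribed pattern. The isotropy groups are the automorphism groups of the complexes, and they act freely on cells.

\subsection*{The substitution}
Subdivide $\C_{k+1}$ barycentrically $d$ times relative to $\B_{k+1}$, that is, leaving the simplices of $\B_{k+1}$ undivided. For a $(k+1)$-complex $O$, let $\Sigma(O)$ be the induced simplicial subdivision. The \emph{carrier} of a simplex is the smallest cell of $O$ containing it. A simplex not lying over $\B_{k+1}$ has the same carrier as one of its vertices.

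The vertices of $\Sigma(\C_{k+1})$ are called \emph{letters}, so each vertex of $\Sigma(O)$ has a letter. The letters in $\B_{k+1}$ are \emph{special}, and the other $N$ letters are \emph{ordinary}.

Intervals are divided into unit edges. In $I=[0,(mN+1)L]$, call $L,2L,\dots,mNL$ \emph{markers}, and assign $m$ of them to each ordinary letter. Put
$$H_b=\{u\in I^d:\text{ some }u_i\text{ is a marker of }b\}$$
for ordinary $b$, and $H_b=I^d$ for special $b$. For a simplex $\tau$, let $H_\tau$ be the intersection of the $H_b$ over its letters. For a set $E$ of letters, let $H(E)=\bigcup_{b\in E}H_b$. Define
$$Y(O)=\bigcup_{\tau}\tau\times H_\tau\ \subset\ \Sigma(O)\times I^d .$$
Let $g$ be a bijection from the vertices of $Y(\C_{k+1})$ to $\{L,2L,\dots,N'L\}$, and pull it back to the vertices of $Y(O)$. With $J=[0,(N'+1)L]$, set
$$\sigma_k(O)=Y(O)\times J^d\times J^d .$$
A vertex $(b,u,p,p')$ of $\sigma_k(O)$ receives the following label.
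\begin{itemize}
\item[(L1)] If the letter of $b$ is ordinary, the set of $i$ such that $u_i$ is one of its markers. Otherwise, the letter itself.
\item[(L2)] For each coordinate of $u,p,p'$, its residue modulo $3$ and whether it is $0$.
\item[(L3)] The truth values of the equations $p_i=g(b,u)$ and $p_i=p'_j$, for all $i,j$.
\end{itemize}
Within a closed star, (L2) determines $u,p,p'$, and then (L1) determines $b$. So $\sigma_k(O)$ is a $k$-complex. Its vertices with colour in $\B_k$ are the $(b,0,0,0)$ with $c(b)\in\B_k\subset\B_{k+1}$. In particular, $\sigma_k$ preserves plainness.

Let $\pi\colon\sigma_k(O)\to O$ be the projection. On cells, $\pi$ denotes the carrier of the first factor. A cell of $\sigma_k(O)$ is a pair $(\delta,v)$, where $\delta$ is a cell of $\sigma_k(\C_{k+1})$ and $v$ is a cell of $O$ of colour $\pi(\delta)$.

\begin{lemma}\label{cross}
If $E_1,\dots,E_s$ are disjoint non-empty sets of letters, then $H(E_1)\cap\dots\cap H(E_s)$ is $(d-s-1)$-acyclic. Consequently $\pi$ is an isomorphism on $H_q$ for $q\le d-2$.
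\end{lemma}
\begin{proof}
Sets containing a special letter may be omitted. For $s=1$, the pair $(I^d,H(E_1))$ is the $d$-th power of the pair formed by $I$ and a non-empty finite set. Its homology therefore lies in degree $d$.

For $s>1$, put $H'=H(E_3)\cap\dots\cap H(E_s)$. Apply induction and the Mayer--Vietoris sequence of $H(E_1)\cap H'$ and $H(E_2)\cap H'$, whose union is $H(E_1\cup E_2)\cap H'$. The last assertion follows from Lemma \ref{fibre}.
\end{proof}

\begin{lemma}\label{shrink}
Let $O,O'$ be connected plain $(k+1)$-complexes.
\begin{itemize}
\item[(i)] Cells within $r$ links in $\sigma_k(O)$ have images within $\lceil r/2\rceil$ links in $O$. So the $r$-pattern at $(\delta,v)$ is determined by $\delta$ and the $\lceil r/2\rceil$-pattern at $v$.
\item[(ii)] The map $\pi$ sends a connected union of $s$ open stars into a connected union of at most $\max(s-1,1)$ open stars.
\item[(iii)] Distinct vertices at distance at most $d$ in $\Sigma(O)$ have distinct letters.
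\item[(iv)] Every isomorphism $\sigma_k(O)\to\sigma_k(O')$ is induced by an isomorphism $O\to O'$.
\end{itemize}
\end{lemma}
\begin{proof}
In a barycentric subdivision, two faces of one simplex have comparable carriers, meaning that one is a face of the other. So two consecutive links project to a single link, and two intersecting open stars project into a single open star. This gives (i) and (ii). Applied to each of the $d$ subdivisions, it shows that the two vertices in (iii) have linked carriers. They then lie in one open star of $O$, on which $c$ is injective.

For (iv), the residues identify the edges in each coordinate direction, with their orientation. Hence an isomorphism preserves $p$ and $p'$. By (L3) it preserves $g(b,u)$, so it commutes with the maps to $\sigma_k(\C_{k+1})$. The vertices of $\Sigma(O)$ with a given letter correspond to the components of the part of $\sigma_k(O)$ over that letter. Two vertices are adjacent exactly when an edge joins their components, by Lemma \ref{cross}. Since $\Sigma(O)$ and $\Sigma(O')$ are flag complexes, we get an isomorphism between them over $\Sigma(\C_{k+1})$. This is an isomorphism $O\to O'$.
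\end{proof}

\subsection*{The groupoid}
Let $Z^k$ be the space of rooted connected $k$-complexes which, for every $j>k$, have the form $\sigma_k\cdots\sigma_{j-1}(O)$ with $O$ plain. It is a decreasing intersection of non-empty compact sets. By Lemma \ref{shrink}(iv), each complex in $Z^k$ is the substitution of a unique complex in $Z^{k+1}$. By (ii),
\begin{equation}\label{star}
\text{an iterate of $\pi$ maps any given finite subcomplex into an open star.}
\end{equation}
An automorphism descends to all levels. By \eqref{star} it eventually sends some cell to a cell of the same colour in a common open star, so it is trivial. Also, by \eqref{star} and Lemma \ref{cross}, the complexes in $Z^k$ are $(d_k-2)$-acyclic.

We add one more complex. The inclusion
$$\widetilde\B_j=\widetilde\B_j\times\{0\}\ \subset\ \widetilde\B_{j+1}\times I^{d_j}\times J^{2d_j}=\sigma_j(\widetilde\B_{j+1})$$
preserves colours, so we may form the increasing union
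$$O^k=\bigcup_{j>k}\sigma_k\cdots\sigma_{j-1}(\widetilde\B_j),\qquad\text{for which}\quad O^k=\sigma_k(O^{k+1}).$$
It is connected, by Lemma \ref{cross} and the connectedness of $\bigcup_j\widetilde\B_j$. The group $B$ acts on it freely, and the vertices of a given colour in $\B_k$ form one $B$-orbit. Hence $\mathrm{Aut}(O^k)=B$.

The rootings of $O^k$ are the \emph{exceptional points}, and they correspond to the cells of $O^k/B$. Let $X^k$ be the union of $Z^k$ and the exceptional points. Then $X^k$ is the set of pairs $(\delta,y)$ with $y\in X^{k+1}$ of colour $\pi(\delta)$. The fibres of $\pi\colon X^k\to X^{k+1}$ are finite and have at least two points.

\begin{lemma}\label{space}
The space $X^k$ is compact. The exceptional points are isolated and form one infinite orbit with isotropy group $B$.
\end{lemma}
\begin{proof}
A pattern containing a vertex with colour in $\B_k$ determines a single point of $X^k$. So exceptional points are isolated. Take a convergent sequence of distinct exceptional points. At each level $j$, only finitely many exceptional points lie within a given distance of $\widetilde\B_j$. So the images of our points at level $j$ subconverge to a plain complex, and the limit lies in $Z^k$. The other assertions follow from the preceding discussion.
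\end{proof}

Put $X=X^1$ and $Z=Z^1$. Let $\G$ be the groupoid on $X$, and $\HH$ its restriction to $Z$, which is principal. The groupoid on $X^k$ is the pullback along $\pi$ of the groupoid on $X^{k+1}$. Choosing one $\delta$ over each colour, we identify $X^{k+1}$ with a clopen subset of $X^k$, and so of $X$. Every map $y\mapsto(\delta,y)$ is then an embedding.

\section{Amenability and homology of the minimal set}\label{min}

\begin{theorem}\label{minimal}
If $(L_k)$ grows fast enough, then $Z$ is a Cantor set and $\HH$ is minimal and almost finite. Moreover, for every non-empty clopen $W\subset Z$:
\begin{itemize}
\item[(i)] for each $N\ge1$, the set $W$ is a disjoint union of $N$ equivalent clopen sets;
\item[(ii)] the group $\F(W)$ is infinite, simple, amenable and acyclic.
\end{itemize}
\end{theorem}

We first examine small patterns. Let $O$ be a plain $(k+1)$-complex and $E$ a set of letters. Let $\Sigma_E(O)$ be the full subcomplex of $\Sigma(O)$ on the vertices with letter in $E$, and let $Y_E(O)$ and $\sigma_E(O)$ be the parts of $Y(O)$ and $\sigma_k(O)$ above it. By Lemma \ref{shrink}(iii),
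\begin{equation}\label{small}
\text{if $|E|\le d$, the vertices of a component of $\Sigma_E(O)$ have distinct letters.}
\end{equation}
A letter is \emph{active} at a cell if one of the coordinates $u_i$ of the cell is within $10$ of one of its markers. At most $d$ letters are active. Whether the cell lies in $\sigma_E(O)$, and its $4$-pattern there, depend on $E$ only through the active letters in $E$.

\begin{lemma}\label{patterns}
\leavevmode
\begin{itemize}
\item[(i)] Every $4$-pattern of $\sigma_E(O)$ occurs in $\sigma_k(O')$, for every plain $O'$ having a cell of dimension at least $d$.
\item[(ii)] Over each simplex of $\Sigma(O)$, the number of cells of $\sigma_k(O)$ with a given $4$-pattern is divisible by $m$.
\end{itemize}
\end{lemma}
\begin{proof}
Label $Y_E(O)$ by (L1) and the part of (L2) concerning $u$.

\begin{claim}
The number of cells over a cell $\beta$ of $Y_E(O)$ with a given $4$-pattern depends only on the $4$-pattern at $\beta$.
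\end{claim}

Fix the shape of a cube in $J^{2d}$ and the residues of its lowest vertex $(p,p')$. The pattern is then determined by the truth values of finitely many equations $p_i=p'_j+a$, $p_i=\alpha+a$ and $p'_j=\alpha+a$, with $|a|\le10$. Here each \emph{anchor} $\alpha$ is an endpoint of $J$ or a value $g(w)$, with $w$ a vertex of the pattern at $\beta$. By \eqref{small}, the anchors are distinct multiples of $L$.

By inclusion--exclusion it suffices to count the solutions of each subsystem of these equations. A subsystem ties the variables into clusters. A cluster tied to two anchors has no solution, as $L\ge100d$. For any other cluster, the number of solutions does not depend on the values $g(w)$. This proves the claim.

(i) Let $\beta$ be a cell of $Y_E(O)$. We may assume that all letters of $E$ are active at $\beta$. Let $\Theta$ be the component of $\Sigma_E(O)$ below $\beta$. It is the order complex of a poset with at most $d$ elements. Such a poset embeds in the face poset of a $(d-1)$-simplex, by sending each element to the set of elements below it. So $\Theta$ is isomorphic to a full subcomplex $\Theta'$ of $\Sigma(O')$, whose vertices have distinct letters by Lemma \ref{shrink}(iii).

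Translate by a multiple of $3$ each coordinate of $\beta$ that is within $10$ of a marker. If the marker belongs to a vertex of $\Theta$, move the coordinate to the same position beside a marker of the corresponding vertex of $\Theta'$. Otherwise move it far from all markers and endpoints. By \eqref{small}, this gives a cell of $Y(O')$ with the same pattern as $\beta$. Now use the claim.

(ii) Permute cyclically the $m$ markers of each letter, together with the cells within $10$ of them. This preserves patterns in $Y(O)$. It gives a free action of $\Z/m$ on the cells of $H_\tau$, since each of them has a marker as a coordinate. Use the claim again.
\end{proof}

\begin{lemma}\label{divide}
The groupoid $\HH$ is minimal, and Theorem \ref{minimal}(i) holds. In particular $Z$ is a Cantor set.
\end{lemma}
\begin{proof}
By Lemma \ref{shrink}(i), any pattern occurring in $Z$ is produced by some $1$-pattern occurring in $Z^k$, for $k$ large. By Lemma \ref{patterns}(i), that $1$-pattern occurs in every complex of $Z^k$. So $\HH$ is minimal.

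Let $h_k(v)$ be the number of points of $W$ above $v\in Z^k$. For large $k$ it depends only on the $1$-pattern at $v$. By Lemma \ref{patterns}(ii), the locally constant function $h_{k+1}$ is then divisible by $m_k$, hence by $N$ if $k$ is large. Distribute the points of $W$ in each fibre equally among $N$ sets, by a locally constant rule.
\end{proof}

The next two lemmas each impose a lower bound on $L_k$ in terms of $L_1,\dots,L_{k-1}$.

\begin{lemma}\label{af}
If $(L_k)$ grows fast enough, then $\HH$ and its restrictions to non-empty clopen sets are almost finite.
\end{lemma}
\begin{proof}
Call the fibres of $Z\to Z^{k+1}$ \emph{tiles}. They are the orbits of a compact open subgroupoid.

Suppose that at most one coordinate $u_i$ of a cell of $\sigma_k(O)$ is within $k+2$ of a marker. Then all cells within $k$ links of it lie over one vertex of $\Sigma(O)$. Over a given cell of $O$, the complex $Y(O)$ has at least $L^{d-1}$ cells, and only $O(L^{d-2})$ of them have two such coordinates. Each cell of level $k$ lies under at least one cell of level $1$, and under at most a number depending on $L_1,\dots,L_{k-1}$.

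So for large $L_k$, at most a fraction $1/k$ of any tile is within $k$ links of its complement. This gives almost finiteness. By minimality, every point is within a bounded distance of a given non-empty clopen set. The traces of the tiles therefore serve for the restriction.
\end{proof}

\begin{lemma}\label{amen}
If $(L_k)$ grows fast enough, then $\F(Z)$ is amenable.
\end{lemma}
\begin{proof}
A \emph{rule} is a radius $r$ together with a choice of a cell in each possible $r$-pattern of level $1$. Every element of $\F(Z)$ is given by a rule. List the finite sets of pairs of rules as $R_1,R_2,\dots$, each one infinitely often. Let $W_k$ be the compact invariant set of rooted $1$-complexes on whose cells each pair in $R_k$ defines two mutually inverse permutations. The free group on $R_k$ maps to the full group of $W_k$.

Fix $L_1,\dots,L_{k-1}$. Let $\Lambda$ be the compact invariant set of all limits of rooted complexes $\sigma_k(O)$, where $O$ varies over connected plain complexes and $L_k\to\infty$. We show that $\Lambda$ is countable.

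Consider a vertex of the root along a convergent sequence. After passing to a subsequence, the root has constant colour and each of the following integers is constant or tends to $\pm\infty$:
\begin{itemize}
\item the offset of each $u_i$ from the nearest marker or endpoint;
\item the offsets of each $p_i$ and $p'_j$ from the endpoints;
\item the differences $p_i-p'_j$.
\end{itemize}
Let $E$ consist of the letters of the markers that stay at bounded offset. By \eqref{small}, we may assume that the component $\Theta$ of $\Sigma_E(O)$ below the root is constant, and so is the assignment of these markers to its vertices. Then $Y(O)$ converges to a subcomplex of $\Theta\times\mathbb R^d$ determined by these data. After a diagonal extraction, for each $i$ the difference $p_i-g(w)$ is eventually constant for at most one vertex $w$ of this limit, and diverges for the others.

So the limit is determined by a finite amount of integer data, and $\Lambda$ is countable. The limit is a subcomplex of $\Theta\times\mathbb R^{3d}$, so it has polynomial growth.

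Thus $\Lambda'=W_k\cap\sigma_1\cdots\sigma_{k-1}(\Lambda)$ is a countable compact set of complexes of polynomial growth. Their automorphism groups act freely, so they are locally of polynomial growth, and amenable. By Lemma \ref{countable}, the group generated by $R_k$ over $\Lambda'$ has a non-empty finite subset $\Omega$ with $|\Omega\setminus s\Omega|\le|\Omega|/k$ for $s\in R_k$.

These inequalities are witnessed by finitely many relations, which hold on a neighbourhood of $\Lambda'$ in $W_k$. By compactness, for large $L_k$ they hold on every complex in $W_k$ of the form $\sigma_1\cdots\sigma_k(O)$ with $O$ plain. Choose $L_k$ so.

Now let $S\subset\F(Z)$ be finite. For infinitely many $k$ it is given by $R_k$, and then $Z\subset W_k$. Lift $\Omega$ to the free group and push its characteristic function forward to $\langle S\rangle$. The result $h$ satisfies $\|h-sh\|_1\le\frac2k\|h\|_1$ for $s\in S$. So $\langle S\rangle$ is amenable.
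\end{proof}

\begin{lemma}\label{homology}
We have $H_q(\HH;M)=0$ for all $q>0$ and all abelian groups $M$.
\end{lemma}
\begin{proof}
Orient each colour. A \emph{local $q$-chain} of level $k$ is a locally constant $M$-valued function on the points of $Z^k$ rooted at a $q$-cell. It defines an infinite cellular chain on each complex in $Z^k$, so local chains form a chain complex.

This complex computes $H_q(\HH;M)$ for $q\le d_k-2$. Indeed, groupoid homology is a $\mathrm{Tor}$ over the ring $C_c(\HH,\Z)$, see \cite[\S2]{Li}. The cellular chain complexes of the complexes in $Z^k$ are the stalks of a complex of projective modules over this ring, with one summand for each colour. Since the stalks are $(d_k-2)$-acyclic, it is a resolution in the required range.

Fix a cellular chain map from $\sigma_k(\C_{k+1})$ to $\C_{k+1}$ that preserves the augmentation and is carried by $\pi$. It lifts to a map between the resolutions of levels $k$ and $k+1$. By Lemma \ref{shrink}(i), it sends a local chain depending on $r$-patterns to one depending on $(\lceil r/2\rceil+1)$-patterns. So any class is represented, at some level $k$ with $d_k\ge q+2$, by a local cycle $z$ depending only on $3$-patterns.

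Let $O$ be a complex in $Z^{k+1}$ and $E$ a set of letters. By Lemma \ref{patterns}(i), we can evaluate $z$ on the $3$-patterns of $\sigma_E(O)$. The result is a cycle, because the cycle condition is read on $4$-patterns. Extending it by zero gives a local cycle $z_E$. Its value at a cell depends only on the active letters in $E$, and at most $d$ letters are active. M\"obius inversion therefore gives
$$z=\sum_{|E|\le d}\ \sum_{E'\subset E}(-1)^{|E\setminus E'|}z_{E'} .$$

For $|E'|\le d$, the components of $\sigma_{E'}(O)$ embed in $\sigma_k(\C_{k+1})$, by \eqref{small}. So they have bounded size, and we can select a base cell in each by a locally constant rule. The restriction of $z_{E'}$ to a component is a finite cycle, so it bounds in $\sigma_k(O)$. The same filling works for all nearby points of $Z^k$. By compactness, $z_{E'}$ is the boundary of a local chain, and hence so is $z$.
\end{proof}

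\begin{proof}[Proof of Theorem \ref{minimal}]
In view of Lemmas \ref{divide}--\ref{amen}, it remains to show that $\F(W)$ is acyclic and simple. The group $H_0(\HH)$ is divisible by (i). It is torsion-free because $H_1(\HH;\Z/p)=0$ for all primes $p$. Restriction to $W$ does not change groupoid homology, so $\F(W)$ is acyclic by Theorem \ref{li}. In particular it is perfect, and so simple by Theorem \ref{matui}(iii).
\end{proof}

\section{The exceptional orbit}\label{exts}

Fix $(L_k)$ as in Theorem \ref{minimal}. A clopen set $V\subset X$ is \emph{large} if it meets $Z$. By Lemma \ref{space} the other clopen sets are finite. The exceptional orbit accumulates on $Z$, hence on all of $Z$ by minimality. So a large set meets every orbit in an infinite set.

An inequality involving $\mu$ is understood to hold for all invariant probability measures of $\HH$, extended by zero to $X$. Note that $\mu(X^{k+1})\le\mu(X^k)/2$.

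\begin{theorem}\label{ext}
Let $V$ be large.
\begin{itemize}
\item[(i)] If $\mu(T)<\mu(V)$, then $T$ embeds in $V$.
\item[(ii)] If $T\subset V$ is clopen, every embedding $T\to V$ extends to an element of $\F(V)$.
\item[(iii)] There is an exact sequence $1\to B\wr\Sf\to\F(V)\to\F(V\cap Z)\to1$.
\item[(iv)] The group $\F(V)$ and all its integral homology groups are finitely generated.
\end{itemize}
\end{theorem}
\begin{proof}
An embedding $T\cap Z\to V\cap Z$ extends to an embedding of a cofinite subset of $T$ in $V$. Two extensions differ at finitely many points.

For (i), extend an embedding given by Theorem \ref{matui}(i). The complement of its range is large, so it has room for the remaining exceptional points.

An element of $\F(V\cap Z)$ extends to an equivalence $V\setminus F_1\to V\setminus F_2$, with $F_1,F_2$ finite. The index $|F_1|-|F_2|$ defines a homomorphism to $\Z$, which vanishes because $\F(V\cap Z)$ is perfect. So every such extension can be completed to an element of $\F(V)$. The kernel of restriction to $Z$ consists of the finitely supported bisections on the exceptional orbit. This proves (iii).

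In (ii), the complements in $V\cap Z$ of the source and of the range are equivalent, by Theorem \ref{matui}(ii). So the embedding extends to an equivalence between cofinite subsets of $V$, and then to all of $V$ as above.

For (iv), decorate the cells of the complexes in $V$ by $0$ and $1$ in all possible ways. This gives a Cantor set, on which moving the root defines a groupoid with infinite orbits. There is $r$ such that every cell is within $r$ links of a cell in $V$. The moves by at most $2r+1$ links, restricted to prescribed patterns of a large fixed radius, therefore generate the groupoid. Their products prescribe arbitrarily large patterns, so the groupoid is expansive.

Its alternating group is finitely generated by Theorem \ref{nek}. Restriction to the zero decoration maps it onto $\A(V)$, since $3$-cycles of small clopen sets lift. Now $\A(V)$ maps onto the simple group $\F(V\cap Z)$. It contains the normal closure of the finitary alternating group in $B\wr\Sf$, which has index $2$ because $B$ is perfect. Hence $\F(V)$ is finitely generated.

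Finally, $H_q(B\wr\Sf)=H_q(\Sf)$ because $B$ is acyclic, and this group is finite for $q>0$ by \cite{Na}. The infinite simple group $\F(V\cap Z)$ acts on it trivially, and is acyclic. The spectral sequence of (iii) gives $H_q(\F(V))\cong H_q(\Sf)$.
\end{proof}

\section{Complexes of embeddings}\label{emb}

The \emph{type} of $v\in X^k$ is the set of colours of the cells in the open star of the root. Let $[v]\subset X^k$ be the clopen set of points with the same type as $v$. If $v'$ is a face of $v$, then moving the root to its coface of colour $c(v)$ is an embedding $[v']\to[v]$. Composition with this embedding will be called restriction.

\begin{definition}
Let $U$ be large and $x\in U$. The complex $Q_k=Q_k(U,x)$ has one cell $(v,e)$ for each $v\in X^k$ and each embedding $e\colon[v]\to U$ with $e(v)=x$. This cell is a copy of the root of $v$, and its faces are obtained by restricting $e$.
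\end{definition}

\begin{theorem}\label{Q}
If $d_k\ge n+2$ and $\mu(U)>(2n+5)\mu(X^k)$, then $Q_k(U,x)$ is $n$-acyclic for every $x\in U$.
\end{theorem}

We need two lemmas. For a set $\mathcal E$ of embeddings $T\to U$, with $T\neq\emptyset$, let $\mathcal W(\mathcal E)$ be the simplicial complex of finite subsets of $\mathcal E$ with pairwise disjoint ranges.

\begin{lemma}\label{match}
If $\mathcal E$ contains all embeddings of $T$ in a clopen set $U_0\subset U$ with $\mu(U_0)>(2n+3)\mu(T)$, then $\mathcal W(\mathcal E)$ is $n$-acyclic.
\end{lemma}
\begin{proof}
We use induction on $n$. There is nothing to prove for $n<-1$. Otherwise choose $e_0\colon T\to U_0$, by Theorem \ref{ext}(i). Call a vertex \emph{bad} if its range meets that of $e_0$, and filter the augmented chain complex by the number of bad vertices.

For $s\ge1$, the $s$-th quotient is a sum over the simplices $\rho$ with $s$ vertices, all bad. The summand is the augmented chain complex of $\mathcal W(\mathcal E_\rho)$ shifted by $s$, where $\mathcal E_\rho$ consists of the members of $\mathcal E$ disjoint from $\rho$ and $e_0$. Removing these $s+1$ ranges from $U_0$ leaves measure greater than $(2(n-s)+3)\mu(T)$. By induction the quotient has no homology in degrees $\le n$.

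So every class of degree $\le n$ comes from the subcomplex without bad vertices. That subcomplex lies in a cone with apex $e_0$.
\end{proof}

\begin{lemma}\label{glue}
Let $F$ be a finite complex. To each cell $j$ assign a clopen set $A_j\subset T$, with $A_{j'}\subset A_j$ when $j'$ is a face of $j$. For $S\subset T$, let $D_S$ be the subcomplex of cells $j$ with $S\not\subset A_j$. Assume that $\mu(U)>(2n+4)\mu(T)$ and that
$$H_q(F,D_S)=0\qquad\text{for all }q\le n\text{ and all }S\ne\emptyset .$$
Let $\widehat F$ be the complex of pairs $(j,e)$ with $e\colon A_j\to U$ an embedding. Then $\widehat F\to F$ is an isomorphism on $H_q$ for $q\le n$.
\end{lemma}
\begin{proof}
We may assume $T\ne\emptyset$. Let $\mathcal W$ be the complex formed from all embeddings $T\to U$. An embedding $e$ of a subset of $T$ is \emph{compatible} with a vertex $a$ of $\mathcal W$ if $e(y)=a(y')$ implies $y=y'$. For a simplex $\rho$ of $\mathcal W$, let $\widehat F_\rho$ consist of the cells $(j,e)$ with $e$ compatible with all vertices of $\rho$.

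By Lemma \ref{match}, the complex $\mathcal W$ is $n$-acyclic. So is the subcomplex of simplices compatible with a given $e$, by taking $U_0=U\setminus e(A_j)$. Hence the double complexes $\bigoplus_\rho C_*(\widehat F_\rho)$ and $\bigoplus_\rho C_*(F)$ compute the homology of $\widehat F$ and of $F$ in degrees $\le n$. It suffices to show that the kernel of each surjection $C_*(\widehat F_\rho)\to C_*(F)$ has no homology in degrees $\le n$.

Fix $a\in\rho$, and let $\mathcal E$ be the set of embeddings $T\to U$ compatible with $\rho$. For a clopen set $A\subset T$ and $e\in\mathcal E$, let $\epsilon_Ae$ agree with $e$ on $A$ and with $a$ off $A$. Compatibility gives $\epsilon_Ae\in\mathcal E$. We have $\epsilon_A\epsilon_{A'}=\epsilon_{A\cap A'}$, and $\epsilon_A\mathcal E$ is in bijection with the set of compatible embeddings of $A$.

Let $M$ be the kernel of the augmentation $\Z\mathcal E\to\Z$. The complex to be studied is $\bigoplus_j\epsilon_{A_j}M$, with boundary given by these idempotents and the incidence numbers of $F$. Decompose $M$ into joint eigenspaces of the finitely many commuting idempotents $\epsilon_{A_j}$.

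For a non-zero eigenspace $M'$, let $S$ be the intersection of $T$ and the sets $A_j$ for which $\epsilon_{A_j}=1$ on $M'$. Then $\epsilon_S=1$ on $M'$, whereas $\epsilon_\emptyset=0$ on $M$. So $S\ne\emptyset$, and $\epsilon_{A_j}=1$ on $M'$ exactly when $S\subset A_j$. The corresponding summand is $C_*(F,D_S)\otimes M'$, which has no homology in degrees $\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Q}]
The hypotheses persist when $k$ increases. We construct a map $Q_k\to Q_{k+1}$ that is an isomorphism on $H_q$ for $q\le n$, and then show that every cycle dies eventually.

Let $\beta$ be a cell of $Y(\C_{k+1})$, and let $v\in X^{k+1}$ have the carrier of $\beta$ as its colour. A coface of $\beta$ \emph{lifts at $v$} if its carrier belongs to the type of $v$. Let $R(\beta,v)$ be the set of $y\in X^{k+1}$ of the same colour as $v$ at which the same cofaces of $\beta$ lift. For every cube $j$ of $J^{2d}$,
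$$[v]\subset R(\beta,v)=\{y:\ (\beta\times j,y)\text{ has the same type as }(\beta\times j,v)\}.$$
Let $Q'$ be the complex of triples $(\beta,v,e)$, where $e\colon R(\beta,v)\to U$ is an embedding with $e(v)=x$. The cell is a copy of $\beta$, and faces are again given by restriction. Forgetting the coordinates in $J^{2d}$, then those in $I^d$, and restricting $e$ each time, we get maps
$$Q_k\longrightarrow Q'\longrightarrow Q_{k+1}.$$
Here $Q_{k+1}$ carries the subdivision pulled back from $\Sigma(\C_{k+1})$.

\smallskip\noindent\emph{Step 1: the map $Q_k\to Q'$.}
Fix a cell $(\beta,v,e_0)$ of $Q'$. Let $T$ be the set of triples $(\beta',t,y)$ such that:
\begin{itemize}
\item $\beta'$ is a cell of $Y(\C_{k+1})$, and $y\in X^{k+1}$ has the carrier of $\beta'$ as its colour;
\item $t=(t_1,\dots,t_d,t'_1,\dots,t'_d)$ is a difference of two vertices of $J^{2d}$;
\item $(\beta',t)\ne(\beta,0)$.
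\end{itemize}
There are as many vectors $t$ as cubes in $J^{2d}$, so we may identify $T$ with a clopen subset of $X^k$.

Let $A_j\subset T$ consist of the triples for which $j+t$ is a cube of $J^{2d}$ and $(\beta'\times(j+t),y)$ has the same type as $(\beta\times j,v)$. Then $[(\beta\times j,v)]=R(\beta,v)\sqcup A_j$, compatibly with passage to faces of $j$. So the fibre over our cell is the complex $\widehat F$ of Lemma \ref{glue}, with $F=J^{2d}$ and with $U$ replaced by the complement of the range of $e_0$.

By the definition of the labels, $(\beta',t,y)\in A_j$ if and only if three conditions hold.
\begin{itemize}
\item[(a)] The stars of $(\beta,v)$ and $(\beta',y)$ in their complexes $Y(\cdot)$ are isomorphic, preserving (L1) and the labels of $u$. Write $w\mapsto w'$ for the resulting map on vertices.
\item[(b)] In each of the $2d$ coordinates, translation by $t$ identifies the labelled stars in $J$.
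\item[(c)] At the vertices of the closed star, each equation in (L3) has the same truth value before and after the translation and the map $w\mapsto w'$.
\end{itemize}
Each single condition involves at most one of the coordinates $p_i$, and at most one of the coordinates $p'_l$.

Let $\emptyset\ne S\subset T$. We claim that $H_q(J^{2d},D_S)=0$ for $q<d$.

Suppose first that some $(\beta',t,y)\in S$ has $\beta'\ne\beta$ or some $t'_l\ne0$. Fix a cube $j'$ in the second factor $J^d$. By the last observation, the slice of $D_S$ over $j'$ is either all of $J^d$ or a set $\bigcup_i\{p:p_i\in E_i\}$, where $E_i\subset J$ is the subcomplex on which a condition involving $p_i$ fails. In the second case every $E_i$ is non-empty:
\begin{itemize}
\item if $t_i\ne0$, then $E_i$ contains an endpoint of $J$, by (b);
\item if $t_i=0$ and $t'_l\ne0$, then $E_i$ contains the $l$-th coordinate of a vertex of $j'$, by (c);
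\item if $t_i=0$ and $\beta'\ne\beta$, some vertex $w$ of $\beta$ has $g(w')\ne g(w)$, and $E_i$ contains $g(w)$, by (c).
\end{itemize}
So the slice of the pair is $\prod_{i=1}^d(J,E_i)$, whose homology lies in degree $d$. Filtering by $\dim j'$ proves the claim.

Otherwise, an element of $S$ has all $t'_l=0$ and some $t_i\neq0$. Exchange the roles of the two factors $J^d$, and use the equations $p_i=p'_l$ as in the second item. This proves the claim in all cases.

By Lemma \ref{glue} the fibres are $n$-acyclic. By Lemma \ref{fibre}, the map $Q_k\to Q'$ is an isomorphism on $H_q$ for $q\le n$.

\smallskip\noindent\emph{Step 2: the map $Q'\to Q_{k+1}$.}
A simplex of the subdivided $Q_{k+1}$ is a triple $(\tau,v,e_0)$, where $\tau$ is a simplex of $\Sigma(\C_{k+1})$ with carrier $c(v)$. Its fibre is again a complex $\widehat F$. This time $F=H_\tau$, the set $T$ consists of the points of colour $c(v)$ outside $[v]$, and $A_j=R(\tau\times j,v)\setminus[v]$. If $c(v)$ has a vertex in $\B_{k+1}$, then $v$ is the only point of its colour and $\widehat F=F$. Assume that it has none.

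For $y\in T$, let $E_y$ be the set of letters $b$ such that $\tau\cup\{b\}$ is a simplex whose carrier is in the type of exactly one of $v$ and $y$. This set is disjoint from $\tau$. It is non-empty, since the two types differ and every coface of $c(v)$ is the carrier of some $\tau\cup\{b\}$. The carrier of a simplex $\tau'\supset\tau$ lies in a given type exactly when the carriers of all $\tau\cup\{b\}$, $b\in\tau'$, do. Hence $y\notin A_j$ if and only if $j\subset H(E_y)$, and
$$D_S=H_\tau\cap H\Big(\bigcup_{y\in S}E_y\Big).$$
By Lemma \ref{cross}, both $\widetilde H_q(F)$ and $H_q(F,D_S)$ vanish for $q\le d-2-\dim\tau$. In either case the fibre is therefore $(n-\dim\tau)$-acyclic, by Lemma \ref{glue}. So Lemma \ref{fibre} applies again.

\smallskip\noindent\emph{Step 3: the limit.}
The complex $Q_k$ is non-empty, because an arrow ending at $x$ extends to an embedding by Theorem \ref{ext}(i). Consider a finite subcomplex, with cells $(v_1,e_1),\dots,(v_s,e_s)$. We show that its map to $Q_l$ is zero on reduced homology for large $l$. By Steps 1 and 2 this will finish the proof.

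Suppose that $x$ is exceptional. By the definition of $O^k$, for large $l$ all the $v_i$ project to points with colour in $\B_l$. For such a point $v$ we have $[v]=\{v\}$, so an embedding with $e(v)=x$ is just an arrow from $v$ to $x$. The part of $Q_l$ over $\B_l$ is therefore $\widetilde\B_l$, and $Q_l\to Q_{l+1}$ restricts to the inclusion $\widetilde\B_l\subset\widetilde\B_{l+1}$. The union of these complexes is contractible, and we are done.

Suppose that $x\in Z$. The isotropy at $x$ is trivial, so the $v_i$ are cells of one complex. Choose $r$ so large that the $r$-pattern at each $v_i$ contains $v_1$, and that $e_1^{-1}e_i$ is the corresponding move of the root at all points having this pattern. By \eqref{star}, the union of these patterns projects into the open star of a cell $v_0$ at some level $l$.

For $y\in[v_0]$, the open stars of $y$ and $v_0$ are isomorphic, and so are their preimages at level $k$. The cells $y_i$ corresponding to $v_i$ therefore have the same $r$-patterns as $v_i$. Hence all the $e_i$ induce the same embedding $e_0\colon[v_0]\to U$, through $y\mapsto y_i$. Our finite subcomplex is thus mapped into the open star of $(v_0,e_0)$ in $Q_l$, which is contractible.
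\end{proof}

\section{Type $\FP_\infty$}\label{fin}

Taking $V=X$ in the next theorem completes the proof of Theorem \ref{B}.

\begin{theorem}\label{FP}
For every large $V$, the group $\F(V)$ is of type $\FP_\infty$.
\end{theorem}

All these groups are of type $\FP_1$, by Theorem \ref{ext}(iv). Assume that all are of type $\FP_n$, and write $K_V=K_{\F(V)}$. We must show that $K_V$ is finitely generated.

By Theorem \ref{minimal}(i), we can write $V$ as the disjoint union of a finite set $V_0$ and $6n+10$ equivalent large sets $T_1,T_2,\dots$. Put
$$V_s=V_0\cup T_1\cup\dots\cup T_s,\qquad U=V_{2n+3},$$
so that $\mu(V)>3\mu(U)$.

\begin{lemma}\label{corner}
Modulo a finitely generated submodule, $K_V$ is generated by the image of $K_U$.
\end{lemma}
\begin{proof}
Let $s>2n+3$. The complex of disjoint embeddings $T_1\to V_s$ is $n$-acyclic, by Lemma \ref{match}. For $q\le n+1$, the group $\F(V_s)$ is transitive on its $q$-simplices, by Theorem \ref{ext}(ii). The stabilizer is $\F(V_{s-q-1})\times\mathrm{Sym}(q+1)$. So the chain modules are of type $\FP_n$, and the one in degree $0$ is induced from the trivial module of $\F(V_{s-1})$.

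By Lemma \ref{syz}, the image of $K_{V_{s-1}}$ generates $K_{V_s}$ modulo a finitely generated submodule. Now iterate.
\end{proof}

Choose $k$ satisfying the hypotheses of Theorem \ref{Q} for $U$. For each of the finitely many types $t$ in $X^k$, let $X_t$ be the set of points of that type, and fix a copy $U_t\subset U$ of $X_t$. The sets $U\setminus U_t$ are large.

\begin{lemma}\label{avoid}
There is a finitely generated submodule $K_0\subset K_U$ such that, for every $x\in U$,
$$K_U=K_0+\sum_t\ \sum_{\substack{h\in\F(U)\\ x\in h(U_t)}}h\,\iota(K_{U\setminus U_t}).$$
\end{lemma}
\begin{proof}
Let $C(\cdot)$ denote locally constant integer functions, and let $\mathcal R=C(U)\rtimes\F(U)$. Consider the $\mathcal R$-modules
$$C_q=\bigoplus_{t}\ \bigoplus_{e\colon X_t\to U}C(e(X_t)),$$
where $t$ runs over the types of $q$-cells. The boundary restricts an embedding along each face embedding $X_{t'}\to X_t$ of codimension one, restricts the function to the new range, and multiplies by the incidence number. Extension by zero gives $C_0\to C(U)$.

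The stalk of this augmented complex at $x$ is the augmented chain complex of $Q_k(U,x)$. By Theorem \ref{Q}, the sequence $C_{n+1}\to\dots\to C_0\to C(U)\to0$ is exact.

By Theorem \ref{ext}(ii), the summand of type $t$ is $\mathcal R1_{U_t}\otimes_{\F(U\setminus U_t)}\Z$. The bimodule $\mathcal R1_{U_t}$ is finitely generated projective on the left and flat on the right. So this summand is of type $\FP_n$, and we may take $\mathcal R1_{U_t}\otimes_{\F(U\setminus U_t)} K_{U\setminus U_t}$ as its module $K(\cdot)$. In the same way, $C(U)=\mathcal R\otimes_{\F(U)}\Z$ has $K(C(U))=C(U)\otimes K_U$.

Lemma \ref{syz} now gives a finitely generated $K_0$ with
$$C(U)\otimes K_U=C(U)\otimes K_0+\sum_{t,h}C(h(U_t))\otimes h\,\iota(K_{U\setminus U_t}).$$
Evaluate the functions at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FP}]
The finitely generated group $\F(U_t\cup(V\setminus U))$ commutes with $\F(U\setminus U_t)$. By Lemmas \ref{central} and \ref{corner}, there is a quotient $M$ of $K_V$ by a finitely generated submodule such that:
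\begin{itemize}
\item $M$ is generated by the image of $K_U$;
\item $K_0$ maps to zero;
\item for each $t$, the image of $K_{U\setminus U_t}$ is fixed by $\F(U_t\cup(V\setminus U))$.
\end{itemize}
We show that $\F(V)$ acts trivially on $M$.

Let $\kappa$ be in the image of $K_U$, and let $x\in U$. By Lemma \ref{avoid}, $\kappa$ is a finite sum of elements, each fixed by a group $\F(h(U_t)\cup(V\setminus U))$ with $x\in h(U_t)$. So $\kappa$ is fixed by $\F(W_x\cup(V\setminus U))$ for some clopen neighbourhood $W_x$ of $x$.

Choose an embedding $a\colon U\to V\setminus U$. By compactness, the involution exchanging $U$ and $a(U)$ is a product of elements of these groups. Hence it fixes $\kappa$.

Since $\F(V\setminus U)$ fixes $\kappa$, the element $h\kappa$ for $h\in\F(V)$ depends only on $e=h|_U$. Call it $\kappa_e$. We have just shown that $\kappa_{\mathrm{id}}=\kappa_a$. By Theorem \ref{ext}(ii), $\F(V)$ is transitive on ordered pairs of disjoint embeddings $U\to V$. So $\kappa_e=\kappa_{e'}$ whenever $e$ and $e'$ have disjoint ranges. As $\mu(V)>3\mu(U)$, any two embeddings are disjoint from a common third one. Thus $\kappa$ is fixed by $\F(V)$.

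It follows that $M$ is a quotient of the coinvariants $(K_V)_{\F(V)}$. If $P_*$ is the resolution defining $K_V$, there is an exact sequence
$$0\longrightarrow H_{n+1}(\F(V))\longrightarrow (K_V)_{\F(V)}\longrightarrow (P_n)_{\F(V)} .$$
Its outer terms are finitely generated abelian groups, the first by Theorem \ref{ext}(iv). So $M$ is finitely generated, and therefore so is $K_V$. Thus $\F(V)$ is of type $\FP_{n+1}$, and the induction is complete.
\end{proof}

\section{Questions and final remarks}\label{QR}

Amenability was obtained in Lemma \ref{amen} from infinitely many independent choices of scale, and we see no way to enforce these choices by finitely many relations.

\begin{que}
Does every recursively presented amenable group embed in an amenable group of type $\mathrm F_\infty$?
\end{que}

In Theorem \ref{B}, the group $B$ lies in a proper normal subgroup of $G$.

\begin{que}
Does every countable amenable group embed in a simple amenable group of type $\FP_\infty$?
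\end{que}

Our groups contain every finite group. So they say nothing about whether amenable groups of finite cohomological dimension are virtually solvable, a problem discussed in \cite{De}.

\begin{que}
Does every countable torsion-free amenable group embed in a torsion-free amenable group of type $\FP_\infty$?
\end{que}

\end{document}
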